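\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\def\de{{\rm d}}
\def\loc{{\rm loc}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\I{\mathcal I}
\def\cL{\mathcal L}
\def\cB{\mathcal B}
\def\cT{\mathcal T}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\eps{\varepsilon}

\title[A fractional approach to dislocation inertia]{A fractional approach to dislocation inertia: the string equation as a limit of elastodynamics}
\author{Claude}
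\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that dislocations in an elastodynamic continuum move like massive strings. We couple the slip on a plane to anisotropic linear elastodynamics through a Riesz potential of order $\alpha$ with finite horizon, following the static theory of Almi, Caponi, Friedrich, and Solombrino~\cite{ACFS}, and through a Peierls potential with core width $\eps$. For $\alpha=0$ this is the classical dynamic Peierls--Nabarro model. As $\alpha$ and $\eps$ vanish, at any relative rate, all solutions with well-prepared data follow the nonlinear string equation predicted in the physical literature, as long as its solution is smooth and satisfies a stability condition.
\end{abstract}

\maketitle

\section{Introduction}

Finding the equation of motion of a dislocation from the dynamics of the surrounding crystal is one of the oldest problems in the theory of crystal defects, see~\cite{Es49,Es53,Fr}. A moving dislocation carries both strain energy and kinetic energy, and both diverge logarithmically at the line. One therefore expects it to behave like a string with a tension and a mass. More precisely, a loop $\Gamma_t$ with normal $n$ and normal speed $v$, bounding a slipped region $A_t$, should make the action
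\begin{equation}\label{e:intro}
\int\bigg(\int_{\Gamma_t}\Psi(v,n)\,\de\cH^1-\int_{A_t}f\,\de y\bigg)\de t
\end{equation}
stationary. Here $f$ is the rescaled applied shear stress, and $\Psi$ is the coefficient of the logarithm in the difference between the strain and kinetic energies of a straight dislocation in uniform motion. For a straight screw dislocation this gives the relativistic dynamics of Frank~\cite{Fr}. For small deflections it gives, in the absence of drag, the vibrating string on which the theory of Granato and L\"ucke~\cite{GL} is built. We refer to~\cite{BDM,HZL,We} for general speeds and orientations, and to~\cite{Lu} for loops. These derivations are formal. They cut off the divergent integrals at a \emph{core-radius} or prescribe the shape of the core, as do more recent treatments of the dynamic Peierls--Nabarro model~\cite{Pe10,Pe14}.

The static part of~\eqref{e:intro} has been justified by $\Gamma$-convergence, on a slip plane in~\cite{ABS,CGM,GM} and in space in~\cite{CGMa,CGO}; see~\cite{St} for recent work on the interaction of loops. Motion laws have been derived when the elastic field is in equilibrium at each time and the slip is overdamped~\cite{DFM,GoMo,PV}. Those proofs use the comparison principle, which is lost in the presence of inertia. For wave equations, the closest result is the derivation by Jerrard~\cite{Je} of timelike minimal surfaces from Ginzburg--Landau models; see also~\cite{KKS} for a rigid particle coupled to a scalar field. The argument of~\cite{Je} relies on Lorentz invariance, which provides coordinates in which the defect is at rest. An elastic solid has several wave speeds and no such coordinates. To our knowledge, the law~\eqref{e:intro} had not been derived rigorously from elastodynamics, even for straight dislocations.

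In this paper we give such a derivation. Our model includes a regularization due to Almi, Caponi, Friedrich, and Solombrino~\cite{ACFS}, developed for static dislocations in the plane. They remove no core, and evaluate the energy on the convolution of the strain with a Riesz potential of small order $\alpha$ and finite horizon~\cite{BCMC}. Since convolutions commute with derivatives, the field equations survive in differential form, and $1/(2\alpha)$ takes the place of $|\log\eps|$. We apply this regularization along the slip plane, to the strain and to the velocity. We also embed it in a two-parameter family whose other endpoint is the Peierls--Nabarro model, so that one proof covers both.

Our main result is Theorem~\ref{t:main}. If the initial slip, energy, and momentum converge to those of a string, then the slip follows the Euler--Lagrange equation of~\eqref{e:intro}, and no energy is radiated at leading order. This holds for arbitrary anisotropy, as long as the limit motion is smooth and stable in the sense of Definition~\ref{d:stable}. In an isotropic solid, this covers straight screw dislocations at all subsonic speeds and straight edge dislocations at all speeds below the Rayleigh speed. It also covers loops of any shape below a speed that depends only on the elastic moduli.

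The proof compares the energy, corrected by the momentum, with a null Lagrangian that calibrates the limit motion, in the spirit of~\cite{Je,JS}. The energy excess alone controls the error in the energy-momentum tensor only through its square root, which is not enough for a Gronwall argument. The same obstacle is known for vortices~\cite{Se}. Here it is decisive that the field solves the equations of elastodynamics exactly, so we can take its Fourier transform in time and along the slip plane. At frequencies nearly normal to the moving line, the equations are elliptic and determine the field from the slip. At all other frequencies, the corrected energy has a strict margin (Proposition~\ref{p:cell}). Freezing the coefficients, as in the theory of $H$-measures~\cite{Ta}, reduces the problem to a one-dimensional fractional estimate for integer-valued functions. This estimate (Lemma~\ref{l:quant}) is a space-time variant of the lower bounds in~\cite{ABS,GM}. Well-prepared data are obtained as the recovery sequences in~\cite{ACFS}, by applying the Riesz potential to an explicit homogeneous field.

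\paragraph*{\bf Outlook}
We consider one slip system without drag, and we do not follow the motion past collisions or loss of stability. The convergence comes without a rate. Solutions of the approximating problem are constructed for all $\alpha\ge0$ and $\eps>0$. For $\eps=0$ the theorem applies to every solution, but we do not prove existence. A natural next step is the regime with a number of loops of the order of the self-energy, in which radiation should survive in the limit.

\paragraph*{\bf Plan of the paper}
Section~\ref{s:prel} fixes the notation and introduces the Riesz potentials. The model and the results are stated in Section~\ref{s:main}. In Section~\ref{s:cell} we study the cell formula for $\Psi$. Convergence is proved in Section~\ref{s:proof}, while solutions and well-prepared data are constructed in Section~\ref{s:exist}. The estimates on Riesz potentials are proved in the Appendix.

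\section{Preliminaries}\label{s:prel}

\subsection{Notation}
Let $N\in\{1,2\}$. We write $x=(y,z)\in\R^N\times\R$, identify the slip plane $\{z=0\}$ with $\R^N$, and set $\Omega\coloneqq\{z\ne0\}$. The case $N=2$ describes loops and the case $N=1$ straight dislocations. Displacements take values in $\R^3$. For $N=1$ they are regarded as functions on $\R^3$ that do not depend on the second coordinate, but integrals are taken over $\R^{N+1}$. Gradients are always taken in $\Omega$, so they have no singular part on the slip plane.

The variables tangential to the slip plane in space-time are $X=(t,y)$, with indices $0,\dots,N$. We denote by $D$ and $\Div$ the gradient and the divergence in $X$. A hat or $\mathcal F$ denotes the unitary Fourier transform in $X$, with dual variable $\eta=(\omega,k)$, and $\langle\eta\rangle\coloneqq(1+|\eta|^2)^{1/2}$. The full gradient is $\partial U\coloneqq(\partial_tU,\nabla U)$. Its values are written $F=(F_0,F')=(F_0,\dots,F_N,F_z)$. We set $\delta_hg\coloneqq g(\cdot+h)-g$ and write $\|\cdot\|_p$ for the $L^p$ norm.

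We fix a unit Burgers vector $b\in\R^3$ with $b\cdot e_3=0$. Let $\mathcal X$ be the space of all $U\in H^1(\Omega;\R^3)$ whose traces satisfy $U^+-U^-=[U]\,b$ for a scalar function $[U]$. We will use the trace inequalities
\begin{equation}\label{e:trace}
\|[U]\|_{H^{1/2}}\le C\|U\|_{H^1},\qquad \|[U]\|_2^2\le C\|U\|_2\|U\|_{H^1},
\end{equation}
both on $\Omega$ and on $\R\times\Omega$.

The elasticity tensor $\C$ is symmetric, vanishes on skew-symmetric matrices, and is positive definite on symmetric ones. Korn's inequality in a half-space gives $\|\nabla U\|_2^2\le C\int_\Omega\C\nabla U:\nabla U\,\de x$ for $U\in\mathcal X$. The mass density is $1$, and we set
$$
e(F)\coloneqq\tfrac12\C F':F'+\tfrac12|F_0|^2,\qquad \cL(F)\coloneqq\tfrac12\C F':F'-\tfrac12|F_0|^2,
$$
$$
\cB(U,\Theta)\coloneqq\iint\big(\C\nabla U:\nabla\Theta-\partial_tU\cdot\partial_t\Theta\big)\,\de x\,\de t.
$$
Given a vector field $Z=(Z^0,\dots,Z^N)$ depending on $(t,x)$, the contraction of its gradient with the energy-momentum tensor is the quadratic form
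\begin{equation}\label{e:T}
\cT_Z(F)\coloneqq\cL(F)\Div Z-\sum_{p\in\{0,\dots,N,z\}}\sum_{q=0}^N\partial_pZ^q\,\frac{\partial\cL}{\partial F_p}(F)\cdot F_q.
\end{equation}

\subsection{A family of Riesz potentials with finite horizon}
Fix a radial function $\varrho\in C_c^\infty(\R^N)$, supported in the unit ball, with $\varrho\ge0$, $\int\varrho=1$, and nonnegative Fourier transform. Set $\varrho_s\coloneqq s^{-N}\varrho(\cdot/s)$, and let $\varrho_0$ be the Dirac mass. Convolution with $\varrho_s$ always acts on the variable $y$.

\begin{definition}
For $(\alpha,\eps)\in[0,\frac14]^2\setminus\{(0,0)\}$ we define
$$
\I g=\I^\alpha_\eps g\coloneqq\eps^\alpha g+\alpha\int_\eps^1(\varrho_s*g)\,s^{\alpha-1}\,\de s,\qquad \ell=\ell(\alpha,\eps)\coloneqq\int_\eps^1s^{2\alpha-1}\,\de s.
$$
\end{definition}

\begin{remark}
The operator $\I$ is the convolution with a probability measure on the unit ball. If $\eps=0$, its kernel is $\alpha|y|^{\alpha-N}\int_{|y|}^\infty\varrho(r)r^{N-1-\alpha}\,\de r$. This is a Riesz kernel times a nonincreasing cut-off, as in~\cite{ACFS,BCMC}, and $\ell=1/(2\alpha)$. If $\alpha=0$, then $\I$ is the identity and $\ell=|\log\eps|$. In general $\ell\le|\log\eps|$, and $\ell\to\infty$ as $(\alpha,\eps)\to(0,0)$.
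\end{remark}

The following facts are proved in the Appendix. The constants do not depend on $\alpha$ and $\eps$.

\begin{lemma}\label{l:riesz}
\begin{itemize}
\item[$(i)$] $\I$ is a Fourier multiplier whose symbol satisfies $\max\{\eps^\alpha,(1-\alpha)\langle k\rangle^{-\alpha}\}\le m(k)\le1$.
\item[$(ii)$] For $\chi\in C_c^\infty(\R^N)$ and $w\in C_c^\infty(\R^N;\R^N)$, the operators
$$\mathcal K_\chi\coloneqq\chi-\I\chi\I^{-1},\qquad\mathcal C_w\coloneqq w\cdot\nabla_y-\I(w\cdot\nabla_y)\I^{-1}$$
extend to $L^2(\R^N)$, with norms at most $C\alpha\|\chi\|_{H^5}$ and $C\alpha\|w\|_{H^5}$.
\item[$(iii)$] For every $g\in L^2(\R^{1+N})$ and every unit vector $\xi$,
\begin{equation}\label{e:incr}
\int_0^\infty h^{2\alpha-2}\|\delta_{h\xi}g\|_2^2\,\de h\le\pi\int|\xi\cdot\eta|\,|\widehat{\I g}|^2\,\de\eta+C\alpha\|\I g\|_{H^{1/2}}^2.
\end{equation}
The same holds for functions of $y$ alone.
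\end{itemize}
\end{lemma}

When $\chi$ and $w$ also depend on $(t,z)$, we apply the operators in $(ii)$ for each $(t,z)$. They obey the Leibniz rule, for instance $\partial_p(\mathcal C_wU)=\mathcal C_{\partial_pw}U+\mathcal C_w\partial_pU$, so their norms on $H^1$ are also $O(\alpha)$.

\section{Main Problem}\label{s:main}

\subsection{The model}
Let $W\in C^2(\R)$ be $1$-periodic, with $W(0)=0$ and $W(s)\ge c\dist(s,\mathbb Z)^2$ for some $c>0$. Let $T>0$ and $f\in C_c^\infty(\R^{1+N})$. The \emph{slip} of $U\in\mathcal X$ is $u\coloneqq\I^{-1}[U]$. In other words, $U$ is the regularization by $\I$ of a displacement with jump $ub$. By Lemma~\ref{l:riesz}$(i)$, \eqref{e:trace}, and interpolation,
\begin{equation}\label{e:slip}
\|u\|_{H^{1/4}}\le C\|U\|_{H^1},\qquad\|u\|_2^2\le C\|U\|_2^{1/2}\|U\|_{H^1}^{3/2}.
\end{equation}
We consider stationary points of the action
$$
\iint\cL(\partial U)\,\de x\,\de t+\iint\Big(\frac1\eps W(u)-\ell fu\Big)\de y\,\de t.
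$$
The factor $\ell$ makes the applied stress comparable with the line tension. If $\eps=0$, we require $u$ to be integer-valued and read $\frac1\eps W(u)$ as $0$. For $\eps>0$ the equations are
\begin{equation}\label{e:PN}
\begin{cases}
\partial_t^2U=\operatorname{div}\C\nabla U&\text{in $\Omega$},\\
(\C\nabla U^+)e_3=(\C\nabla U^-)e_3&\text{on $\{z=0\}$},\\
\I\big(b\cdot(\C\nabla U)e_3\big)+\ell f=\frac1\eps W'(u)&\text{on $\{z=0\}$}.
\end{cases}
\end{equation}
For $\alpha=0$ this is the dynamic Peierls--Nabarro model. The weak form of~\eqref{e:PN} is
\begin{equation}\label{e:weak}
\cB(U,\Theta)+\iint\Big(\frac1\eps W'(u)-\ell f\Big)\I^{-1}[\Theta]\,\de y\,\de t=0
\end{equation}
for all $\Theta\in L^2(0,T;\mathcal X)\cap H^1(0,T;L^2)$ vanishing near $t=0$ and $t=T$. In particular,
\begin{equation}\label{e:bulk}
\cB(U,\Theta)=0\quad\text{for all such $\Theta$ with $[\Theta]=0$}.
\end{equation}
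Variations that move the dislocations are generated by vector fields $Z=(\theta,w)$, with $\theta\in C_c^\infty(0,T)$ and $w\in C_c^\infty((0,T)\times\R^{N+1};\R^N)$. Applied to $\I^{-1}U$, they lead to the balance of configurational forces
\begin{equation}\label{e:inner}
\iint\cT_Z(\partial U)\,\de x\,\de t+\cB(U,\mathcal C_wU)+\iint\Big(\frac1\eps W(u)\Div Z-\ell u\Div(fZ)\Big)\de y\,\de t=0.
\end{equation}

\begin{definition}[Solutions]
A \emph{solution} with data $(U^0,V^0)\in\mathcal X\times L^2$ is a function $U\in L^\infty(0,T;\mathcal X)$ with $\partial_tU\in L^\infty(0,T;L^2)$ such that $(U(t),\partial_tU(t))\to(U^0,V^0)$ in $\mathcal X\times L^2$ as $t\to0$ outside a null set, and such that the following holds. If $\eps>0$, then $U$ satisfies~\eqref{e:weak}. If $\eps=0$, then $u$ is integer-valued and $U$ satisfies~\eqref{e:bulk} and~\eqref{e:inner}.
\end{definition}

\begin{proposition}\label{p:exist}
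Let $\eps>0$. For all data in $\mathcal X\times L^2$ there is a solution, and every solution satisfies~\eqref{e:inner}.
\end{proposition}

By~\eqref{e:slip}, the slip of a solution belongs to $C([0,T];L^2)$. The energy is
$$\cE(t)\coloneqq\int_\Omega e(\partial U(t))\,\de x+\frac1\eps\int_{\R^N}W(u(t))\,\de y,$$
and~\eqref{e:inner} with $w=0$ gives, for a.e.\ $t$,
\begin{equation}\label{e:energy}
\cE(t)=\cE(0)+\ell\int f(t)\big(u(t)-u(0)\big)\,\de y-\ell\int_0^t\!\!\int\partial_tf(s)\big(u(s)-u(0)\big)\,\de y\,\de s.
\end{equation}

\subsection{The string equation}
We define $\Psi$ by a cell formula. Let $\mathcal P$ be the space of complex vector fields $\Phi\in H^1(\R\setminus\{0\})$, with three components, such that $\Phi(0^+)-\Phi(0^-)=[\Phi]\,b$ for a complex number $[\Phi]$. We extend each real quadratic form $Q$ to complex arguments by $Q(F)\coloneqq Q(\operatorname{Re}F)+Q(\operatorname{Im}F)$, and we set
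$$
\partial^\eta\Phi\coloneqq(i\eta_0\Phi,\dots,i\eta_N\Phi,\Phi'),\qquad\|\Phi\|_\eta\coloneqq\|\partial^\eta\Phi\|_2,\qquad Q^\eta(\Phi)\coloneqq\int_\R Q(\partial^\eta\Phi)\,\de z.
$$
The \emph{subsonic cone} $\mathcal S$ is the set of all $\eta$ for which $\cL^\eta$ is coercive on $H^1(\R)=\{[\Phi]=0\}$. It is open and contains $(0,k)$ for every $k\neq0$. We define
\begin{equation}\label{e:Psi}
\Psi(\eta)\coloneqq\frac1\pi\min\{\cL^\eta(\Phi):\Phi\in\mathcal P,\ [\Phi]=1\}\quad\text{for $\eta\in\mathcal S$}.
\end{equation}
This function is smooth, even, and positively $1$-homogeneous, see Lemma~\ref{l:Psi}. By~\eqref{e:prelog} below, it is the prelogarithmic factor described in the introduction.

Let $(\Gamma_t)_{t\in[0,T]}$ be a smooth isotopy of finitely many disjoint embedded closed curves in $\R^2$, or of finitely many distinct points if $N=1$. Let $\Sigma\coloneqq\{(t,y):y\in\Gamma_t\}$. Let $u^*\colon[0,T]\times\R^N\to\mathbb Z$ have bounded support, be locally constant off $\Sigma$, and jump by one across $\Sigma$. Near $\Sigma$, we denote by $\phi(t,\cdot)$ the signed distance to $\Gamma_t$, positive on the side where $u^*$ is larger. We write $\nu=(v,n)\coloneqq D\phi$. Thus $\Gamma_t$ moves with velocity $-vn$.

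\begin{definition}[Stable motions]\label{d:stable}
We say that $u^*$ solves the \emph{string equation} if $\nu\in\mathcal S$ and
\begin{equation}\label{e:string}
\Div\big(\nabla_\eta\Psi(D\phi)\big)+f=0\quad\text{on $\Sigma$}.
\end{equation}
We call it \emph{stable} if there are $c>0$ and a smooth field $w\colon\Sigma\to\R^N$ with $w\cdot n=-v$ such that, at every point of $\Sigma$,
\begin{itemize}
\item[(S1)] $(-w\cdot k,k)\in\mathcal S$ for all $k\ne0$;
\item[(S2)] $\psi_w(k)\coloneqq\Psi(-w\cdot k,k)$ satisfies $\psi_w(k)\ge\nabla\psi_w(n)\cdot k+c|k-n|^2$ for all $|k|=1$.
\end{itemize}
\end{definition}

Equation~\eqref{e:string} is the Euler--Lagrange equation of~\eqref{e:intro}. Condition (S2) says that, for an observer moving with the line, a straight segment costs strictly less than any zigzag with the same endpoints.

\subsection{Main results}
We fix a sequence $(\alpha_j,\eps_j)\to(0,0)$ in $[0,\frac14]^2\setminus\{(0,0)\}$ and write $\ell_j\coloneqq\ell(\alpha_j,\eps_j)$. The choices $\alpha_j\equiv0$ and $\eps_j\equiv0$ are both allowed.

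\begin{definition}[Well-prepared data]
Data $(U_j^0,V_j^0)$, with slips $u_j^0$ and energies $\cE_j(0)$, are \emph{well prepared} for $u^*$ if
\begin{gather}
u_j^0\to u^*(0)\ \text{ in $L^1_\loc(\R^N)$},\qquad\ell_j^{-1/2}(U_j^0,V_j^0)\rightharpoonup0\ \text{ in $\mathcal X\times L^2$},\label{e:W1}\\
\ell_j^{-1}\cE_j(0)\to\int_{\Gamma_0}\big(\Psi(\nu)-v\,\partial_\omega\Psi(\nu)\big)\,\de\cH^{N-1},\label{e:W2}\\
\ell_j^{-1}\int\chi\,V_j^0\cdot\partial_{y_i}U_j^0\,\de x\to-\int_{\Gamma_0}\chi\,\partial_\omega\Psi(\nu)\,n_i\,\de\cH^{N-1}\label{e:W3}
\end{gather}
for all $\chi\in C_c^\infty(\R^{N+1})$ and $i=1,\dots,N$.
\end{definition}

No assumption is made on the shape of the core, and the data may contain arbitrary sound waves of energy $o(\ell_j)$.

\begin{theorem}[Convergence to the string equation]\label{t:main}
Let $u^*$ be a stable solution of~\eqref{e:string} on $[0,T]$.
\begin{itemize}
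\item[$(i)$] {\bf Convergence of the slip}. Let $U_j$ be any solutions with well-prepared data. Then their slips satisfy
$$\sup_{t\in[0,T]}\|u_j(t)-u^*(t)\|_{L^1(K)}\to0\quad\text{for every compact set $K\subset\R^N$}.$$
\item[$(ii)$] {\bf Concentration of the energy}. For the same solutions and a.e.\ $t$,
$$\ell_j^{-1}\cE_j(t)\to\int_{\Gamma_t}\big(\Psi(\nu)-v\,\partial_\omega\Psi(\nu)\big)\,\de\cH^{N-1}.$$
Moreover, with $d(t,x)\coloneqq\min\{1,\dist(x,\Gamma_t\times\{0\})\}$,
\begin{equation}\label{e:norad}
\ell_j^{-1}\int_0^T\!\!\int_\Omega d^2\,e(\partial U_j)\,\de x\,\de t\to0.
\end{equation}
\item[$(iii)$] {\bf Existence of data}. Well-prepared data for $u^*$ exist.
\end{itemize}
\end{theorem}

\begin{remark}[Straight dislocations]
For $N=1$, equation~\eqref{e:string} is Newton's law
$$\frac{\de}{\de t}\,p(v)=f,\qquad p(v)\coloneqq-\partial_\omega\Psi(v,1),$$
for each dislocation. Stability reduces to $(v,1)\in\mathcal S$ and $\Psi(v,1)>0$. Consider an isotropic solid with shear modulus $\mu$ and wave speeds $c_T<c_L$. Then $\mathcal S=\{|\omega|<c_T|k|\}$, and the classical formulas of~\cite{Es49,We} read
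$$
\Psi(v,n)=\frac{\mu}{4\pi}\bigg(\beta_T\sin^2\vartheta+\frac{4\beta_L\beta_T-(1+\beta_T^2)^2}{\beta_T(1-\beta_T^2)}\cos^2\vartheta\bigg),\qquad\beta_{T,L}\coloneqq\sqrt{1-v^2/c_{T,L}^2},
$$
where $\vartheta$ is the angle between $n$ and $b$. For screw dislocations we obtain the relativistic momentum $p(v)=v/(4\pi\beta_T)$ in the whole range $|v|<c_T$. For edge dislocations, $\Psi$ is positive exactly below the Rayleigh speed.
\end{remark}

\begin{remark}[Loops]
(i) Let $N=2$. Suppose that the static line tension $\psi_0+\psi_0''$ is positive on the unit circle, where primes are angular derivatives. By continuity, there is $v_*=v_*(\C,b)>0$ such that, for $|w|\le v_*$, condition (S1) holds and $\psi_w-2c|\cdot|$ is convex for some $c>0$. This convexity implies (S2). Choosing $w=-vn$, we see that \emph{every smooth solution with $|v|\le v_*$ is stable}. In an isotropic solid with Poisson ratio $\nu_P\in(-1,\frac12)$, the line tension is $\frac{\mu}{4\pi(1-\nu_P)}(1-2\nu_P+3\nu_P\sin^2\vartheta)$, which is always positive.

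(ii) For a graph $y_2=h(t,y_1)$, slipped below, equation~\eqref{e:string} becomes
$$\partial_t\big(\partial_\omega\Psi(\partial_th,\partial_1h,-1)\big)+\partial_1\big(\partial_{k_1}\Psi(\partial_th,\partial_1h,-1)\big)+f=0.$$
Its linearization at rest is the vibrating string with mass $-\partial_\omega^2\Psi$ and tension $\psi_0+\psi_0''$. Since $\partial_\omega^2\Psi<0$ by Lemma~\ref{l:Psi}, condition (S2) makes the equation strictly hyperbolic. Hence, in the setting of (i), every smooth embedded loop with smooth initial speed $|v|<v_*$ generates a stable solution on some time interval.
\end{remark}

\section{Cell formula for the Lagrangian}\label{s:cell}

The goal of this section is Proposition~\ref{p:cell}, a lower bound for the cell problem along a stable motion. We first collect the properties of $\Psi$ and construct a calibration.

\subsection{Properties of the cell formula}

\begin{lemma}\label{l:Psi}
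For $\eta\in\mathcal S$, problem~\eqref{e:Psi} has a unique minimizer $\Phi_\eta$. It depends smoothly on $\eta$, and it decays exponentially as $|z|\to\infty$ together with its derivatives in $z$ and $\eta$, locally uniformly in $\eta$. The function $\Psi$ is smooth, even, and positively $1$-homogeneous, and $\partial_\omega^2\Psi<0$. At every point where $\partial_zZ=0$,
\begin{equation}\label{e:envelope}
\frac1\pi\cT_Z^\eta(\Phi_\eta)=\Psi(\eta)\Div Z-\sum_{p,q=0}^N\partial_{\eta_p}\Psi(\eta)\,\partial_pZ^q\,\eta_q.
\end{equation}
\end{lemma}

\begin{proof}
The minimizer is characterized by $[\Phi_\eta]=1$ and $\cL^\eta(\Phi_\eta,\cdot)=0$ on $H^1(\R)$, where $\cL^\eta(\cdot,\cdot)$ is the Hermitian form of $\cL^\eta$. This form is polynomial in $\eta$. Existence, uniqueness, and smoothness thus follow from the Lax--Milgram lemma. On each half-line, $\Phi_\eta$ is a square integrable solution of an ordinary differential system with constant coefficients. By coercivity this system has no imaginary characteristic roots, which gives the decay.

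Conjugation and scaling give $\Phi_{-\eta}=\overline{\Phi_\eta}$ and $\Phi_{\lambda\eta}(z)=\Phi_\eta(\lambda z)$ for $\lambda>0$. Hence $\Psi$ is even and $1$-homogeneous. For fixed $k$ we have $\Psi=g(\omega^2)$, where $g$ is a minimum of affine functions. So $g''\le0$ and $g'=-\frac1{2\pi}\|\Phi_\eta\|_2^2<0$, and therefore $\partial_\omega^2\Psi=2g'+4\omega^2g''<0$.

Finally, let $\xi_p\coloneqq\sum_q\partial_pZ^q\eta_q$. By~\eqref{e:T},
$$\cT_Z^\eta(\Phi)=\cL^\eta(\Phi)\Div Z-\frac{\de}{\de s}\Big|_{s=0}\cL^{\eta+s\xi}(\Phi).$$
We have $\cL^{\eta+s\xi}(\Phi_\eta)\ge\pi\Psi(\eta+s\xi)$, with equality at $s=0$. The two sides therefore have the same derivative at $s=0$, which proves~\eqref{e:envelope}.
\end{proof}

\subsection{A calibration}
From now on, $u^*$ is a stable solution. Fix $r_0\in(0,\frac13)$ such that the $3r_0$-neighborhood of $\Gamma_t$ is tubular for all $t$. There $\phi$ is smooth and $D\phi$ is constant along the normals to $\Gamma_t$. We extend $w$ so that it is constant along the normals and in $z$. We then multiply it by a smooth cut-off with values in $[0,1]$, compactly supported in $\{|\phi|<3r_0\}\times\R$ and equal to $1$ on $\{|\phi|\le2r_0,\ |z|\le1\}$. We still call the result $w$, and we set $Z\coloneqq(1,w)$. On $\{|\phi|<2r_0,\ z=0\}$, conditions (S1)--(S2) hold with $n=\nabla_y\phi$, and
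\begin{equation}\label{e:tangent}
Z\cdot D\phi=0.
\end{equation}
For a function $\theta=\theta(t)$ we have $\cT_{\theta Z}=\theta'Q_0+\theta Q_1$, where $Q_1\coloneqq\cT_Z$ and, with $w\cdot F\coloneqq\sum_{i=1}^Nw_iF_i$,
\begin{equation}\label{e:Q0}
Q_0(F)\coloneqq e(F)+F_0\cdot(w\cdot F)=\tfrac12|F_0+w\cdot F|^2+\tfrac12\big(\C F':F'-|w\cdot F|^2\big).
\end{equation}
At $z=0$ we set $a_i(X,\eta)\coloneqq\frac1\pi Q_i^\eta(\Phi_\eta)$. By Lemma~\ref{l:Psi}, $a_1$ is the right-hand side of~\eqref{e:envelope}, and
$$a_0(X,\eta)=\Psi(\eta)-(Z\cdot\eta)\,\partial_\omega\Psi(\eta).$$

Choose $\gamma\in C_c^\infty(-2r_0,2r_0)$ with $\gamma(s)=1-s^2$ for $|s|\le r_0$ and $0\le\gamma<1$ elsewhere. On the slip plane we define $P\coloneqq\nabla_\eta\Psi(D\phi)$ and
$$
Y\coloneqq\gamma(\phi)(P-P^0Z)=\gamma(\phi)\big(0,\nabla\psi_w(n)\big),\qquad G^p\coloneqq\sum_{q=0}^N\partial_q(Y^pZ^q-Z^pY^q).
$$
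The field $\theta'Y+\theta G$ is the divergence of the skew-symmetric matrix $\theta(Y\otimes Z-Z\otimes Y)$. Hence
\begin{equation}\label{e:null}
\Div(\theta'Y+\theta G)=0,\qquad Y^0=0,\qquad G^0=-\Div Y.
\end{equation}

\begin{lemma}\label{l:calib}
Let $R_0\coloneqq a_0-Y\cdot\eta$ and $R_1\coloneqq a_1-(G-fZ)\cdot\eta$. There are $r_1,c,C>0$ such that, whenever $|k|=1$ and $|\phi(X)|+|\eta-D\phi(X)|\le r_1$, we have $\eta\in\mathcal S$ and
$$Y\cdot\eta\ge c,\qquad R_0\ge c\big(\phi^2+|\eta-D\phi|^2\big),\qquad|R_1|\le CR_0.$$
\end{lemma}

\begin{proof}
Adding (S2) for $k$ and $-k$ gives $\psi_w\ge c$ on unit vectors. Since $Y\cdot D\phi=\gamma(\phi)\psi_w(n)$, the first two claims hold for small $r_1\le r_0$. The strict concavity of $\Psi$ in $\omega$ gives $a_0\ge\psi_w(k)+c(\omega+w\cdot k)^2$. Using (S2) again, we get
$$R_0\ge c(\omega+w\cdot k)^2+\phi^2\psi_w(k)+c(1-\phi^2)|k-n|^2.$$
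Since $\partial_t\phi=-w\cdot n$, this is the lower bound for $R_0$.

Differentiating~\eqref{e:tangent}, we find $\sum_q\partial_pZ^q\partial_q\phi=-(Z\cdot D)\partial_p\phi$. Therefore
$$\nabla_\eta a_1(X,D\phi)=P\Div Z-(P\cdot D)Z+(Z\cdot D)P=\tilde G+Z\Div P,$$
where $\tilde G^p\coloneqq\sum_q\partial_q(P^pZ^q-Z^pP^q)$. On the other hand, $Y\otimes Z-Z\otimes Y=\gamma(\phi)(P\otimes Z-Z\otimes P)$. By~\eqref{e:tangent} and Euler's identity $P\cdot D\phi=\Psi(D\phi)$, we obtain $G=(1-\phi^2)\tilde G+2\phi\Psi(D\phi)Z$. Hence
$$\nabla_\eta R_1(X,D\phi)=\phi^2\tilde G+\big(\Div P+f-2\phi\Psi(D\phi)\big)Z.$$
This is $O(|\phi|)$ by the string equation~\eqref{e:string}. By homogeneity and~\eqref{e:tangent},
$$R_1(X,D\phi)=\nabla_\eta R_1(X,D\phi)\cdot D\phi=O(\phi^2).$$
Taylor's formula in $\eta$ now gives $|R_1|\le C(\phi^2+|\eta-D\phi|^2)$.
\end{proof}

\subsection{Lower bound for the cell problem}
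For $\sigma\ge0$ and a constant $c_0$ to be chosen, we set
$$\mathcal Q_\sigma\coloneqq Q_0-\sigma Q_1-c_0d^2e,\qquad Y_\sigma\coloneqq Y-\sigma(G-fZ).$$
The failure of $\Phi\in\mathcal P$ to solve the equations of elastodynamics at frequency $\eta$ is measured by
$$\|\Phi\|_{\eta,*}\coloneqq\sup\big\{|\cL^\eta(\Phi,\Xi)|:\Xi\in H^1(\R),\ \|\Xi\|_\eta\le1\big\}\le C\|\Phi\|_\eta.$$

\begin{proposition}\label{p:cell}
There are $\sigma_0,c_0\in(0,1)$ and $C>0$ such that the following holds for all $\sigma\in[0,\sigma_0]$, $\eta\ne0$, and $\Phi\in\mathcal P$. At every point $(t,x)$ we have $\mathcal Q_\sigma^\eta(\Phi)\ge0$. At every point with $z=0$ we have
\begin{equation}\label{e:cell}
\mathcal Q_\sigma^\eta(\Phi)\ge\pi|Y_\sigma\cdot\eta|\,|[\Phi]|^2-C\|\Phi\|_\eta\|\Phi\|_{\eta,*}.
\end{equation}
\end{proposition}

\begin{proof}
Both claims are invariant under $(\eta,\Phi)\mapsto(\lambda\eta,\Phi(\lambda\,\cdot))$ for $\lambda>0$, and under $(\eta,\Phi)\mapsto(-\eta,\overline\Phi)$. All coefficients are constant for large $|x|$, so we may let $(t,x)$ vary in a compact set. We will use the trace inequality $|\eta||[\Phi]|^2\le C\|\Phi\|_\eta^2$.

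{\bf Step 1:} \emph{Coercivity.} Let $\eta'\coloneqq(-w\cdot k,k)$. By~\eqref{e:Q0},
\begin{equation}\label{e:split}
Q_0^\eta(\Phi)=\tfrac12(Z\cdot\eta)^2\|\Phi\|_2^2+\cL^{\eta'}(\Phi).
\end{equation}
Multiplying $w$ by a factor in $[0,1]$ can only increase $\cL^{\eta'}$. Thus (S1) and the bound $\psi_w(k)\ge c|k|$ hold at every point. For $k\ne0$ we write $\Phi=[\Phi]\Phi_{\eta'}+\Xi$ with $\Xi\in H^1(\R)$. The two terms are orthogonal for $\cL^{\eta'}$, so
\begin{equation}\label{e:coerc}
\cL^{\eta'}(\Phi)=\pi\psi_w(k)|[\Phi]|^2+\cL^{\eta'}(\Xi)\ge\max\Big\{\pi\psi_w(k)|[\Phi]|^2,\ c\big(|k|^2\|\Phi\|_2^2+\|\Phi'\|_2^2\big)\Big\}.
\end{equation}
The constant is uniform by scaling and compactness. The resulting bound extends to $k=0$ by continuity, with $\psi_w(0)=0$. Hence $Q_0^\eta(\Phi)\ge c\|\Phi\|_\eta^2$, and the first claim holds for small $\sigma_0$ and $c_0$.

{\bf Step 2:} \emph{Frequencies close to the normal.} Let $\mathcal U$ be the set of all $(X,\eta)$ with $k\ne0$ such that $|\phi|+|\pm\eta/|k|-D\phi|<r_1$ for one of the two signs. For $(X,\eta)\in\mathcal U$, we may assume that $|k|=1$ and that the sign is $+$. Write $\Phi=[\Phi]\Phi_\eta+\Xi$. Then
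$$c\|\Xi\|_\eta^2\le\cL^\eta(\Xi)=\cL^\eta(\Phi,\Xi)\le\|\Phi\|_{\eta,*}\|\Xi\|_\eta,$$
so $\|\Xi\|_\eta\le C\|\Phi\|_{\eta,*}$. Since $d=|\phi|$, it follows that
$$\mathcal Q_\sigma^\eta(\Phi)\ge\pi|[\Phi]|^2\big(Y_\sigma\cdot\eta+R_0-\sigma R_1-Cc_0\phi^2\big)-C\|\Phi\|_\eta\|\Phi\|_{\eta,*}.$$
For small $\sigma_0$ and $c_0$, Lemma~\ref{l:calib} gives $Y_\sigma\cdot\eta>0$ and $R_0-\sigma R_1-Cc_0\phi^2\ge0$. This proves~\eqref{e:cell} on $\mathcal U$.

{\bf Step 3:} \emph{Other frequencies.} The pairs $(X,\eta)\notin\mathcal U$ with $|\eta|=1$ form a compact set. By Step 1, the minimum $q(X,\eta)\coloneqq\min\{Q_0^\eta(\Phi):[\Phi]=1\}$ is attained and is continuous on this set. We claim that $q>\pi|Y\cdot\eta|$ there.

By (S2) for $\pm k$, we have $\psi_w(k)\ge|Y\cdot\eta|$. For $k\neq0$, equality requires $X\in\Sigma$ and $k\parallel n$. If $Z\cdot\eta\ne0$, then~\eqref{e:split}--\eqref{e:coerc} give $q>\pi\psi_w(k)$, and the claim follows. If $Z\cdot\eta=0$, then $k\ne0$ and $q\ge\pi\psi_w(k)$. In this case $\psi_w(k)=|Y\cdot\eta|$ would force $X\in\Sigma$ and $\eta\parallel\nu$, contrary to $(X,\eta)\notin\mathcal U$. This proves the claim.

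By compactness, $\pi|Y\cdot\eta|\le(1-c)q$. With Step 1, we obtain
$$Q_0^\eta(\Phi)\ge\pi|Y\cdot\eta||[\Phi]|^2+c\|\Phi\|_\eta^2.$$
Replacing $Q_0$ and $Y$ by $\mathcal Q_\sigma$ and $Y_\sigma$ costs at most $C(\sigma_0+c_0)\|\Phi\|_\eta^2$. This proves~\eqref{e:cell} for small $\sigma_0$ and $c_0$.
\end{proof}

\section{The limit dynamics}\label{s:proof}

Here we prove Theorem~\ref{t:main}$(i)$--$(ii)$. We establish compactness, then a liminf inequality, and finally combine the latter with~\eqref{e:inner}. Throughout, $U_j$ are solutions with well-prepared data and $j$ is large. We drop the index $j$ from $\alpha$, $\eps$, $\ell$, and $\I$.

Let $\bar u_j$ be an integer nearest to $u_j$, so that
\begin{equation}\label{e:round}
\|u_j(t)-\bar u_j(t)\|_2^2\le C\eps\,\cE_j(t).
\end{equation}
Since $\ell\le|\log\eps|$, we have $\eps\ell^p\to0$ for every $p$. The interval of scales $J\coloneqq(\eps\ell,\ell^{-4})$ satisfies
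\begin{equation}\label{e:J}
\ell-5\log\ell\le\int_Jh^{2\alpha-1}\,\de h\le\ell,\qquad\int_J\eps\,h^{2\alpha-2}\,\de h\le\frac1\ell.
\end{equation}
We will use the following consequence. Suppose that $\bar g$ is integer-valued, $\|\I g\|_{H^{1/2}}^2\le A\ell$, and $\|g-\bar g\|_2^2\le A\eps\ell$. Then there is $h\in J$ such that
\begin{equation}\label{e:goodh}
\|\delta_{h\xi}\bar g\|_1\le CAh\quad\text{for all coordinate directions $\xi$}.
\end{equation}
Indeed, $\|\delta_{h\xi}\bar g\|_1\le\|\delta_{h\xi}\bar g\|_2^2\le2\|\delta_{h\xi}g\|_2^2+8A\eps\ell$. By~\eqref{e:incr} and~\eqref{e:J}, the mean of $\sum_\xi h^{-1}\|\delta_{h\xi}\bar g\|_1$ with respect to $h^{2\alpha-1}\de h$ on $J$ is therefore at most $CA$.

\begin{lemma}[Compactness]\label{l:comp}
We have $\cE_j(t)+\|U_j(t)\|_{H^1}^2\le C\ell$ for a.e.\ $t$. Along a subsequence, $u_j(t)$ and $\bar u_j(t)$ converge in $L^1_\loc(\R^N)$, uniformly in $t$, to a function $u\in C([0,T];L^1_\loc)$ with $u(0)=u^*(0)$. Moreover,
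\begin{equation}\label{e:Uzero}
\ell^{-1/2}U_j\to0\quad\text{in $L^2_\loc([0,T]\times\R^{N+1})$}.
\end{equation}
\end{lemma}

\begin{proof}
For $t>0$, let $M(t)$ be the essential supremum of $1+\ell^{-1}(\cE_j+\|U_j\|_2^2)$ on $(0,t)$. For $t\le0$, let $M(t)$ be the initial value of this quantity, which is bounded in $j$. By Korn's inequality and lower semicontinuity, $\|U_j(s)\|_{H^1}^2\le C\ell M(t)$ and $\|u_j(s)-\bar u_j(s)\|_2^2\le C\eps\ell M(t)$ for every $s\in[0,t]$.

{\bf Step 1:} \emph{Continuity in time.} We claim that, for $0\le t_1<t_2\le T$,
\begin{equation}\label{e:lip}
\|\bar u_j(t_2)-\bar u_j(t_1)\|_1\le C\big(t_2-t_1+\ell^{-1}\big)M(t_2).
\end{equation}
For $t\in\R$ let $\tau(t)\coloneqq\max\{t_1,t_2-|t-t_2|\}$, and set
$$g(t)\coloneqq u_j(\tau(t))-u_j(t_1),\qquad\bar g(t)\coloneqq\bar u_j(\tau(t))-\bar u_j(t_1).$$
Then $\I g$ is the jump of $U_j(\tau(t))-U_j(t_1)$, which vanishes outside a time interval of length $2(t_2-t_1)$. By~\eqref{e:trace} in space-time, \eqref{e:goodh} applies with $A=C(t_2-t_1)M(t_2)$. Integrating $\bar g(t+h)-\bar g(t)$ over $t<t_2$, we get
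$$\Big\|\frac1h\int_{t_2}^{t_2+h}\bar g(t)\,\de t\Big\|_1\le C(t_2-t_1)M(t_2).$$
For $|t-t_2|\le h$, estimate~\eqref{e:slip} gives
$$\|\bar g(t)-\bar g(t_2)\|_1\le\|\bar g(t)-\bar g(t_2)\|_2^2\le C(h^{1/2}+\eps)\ell M(t_2)\le C\ell^{-1}M(t_2).$$
The last two inequalities prove~\eqref{e:lip}.

{\bf Step 2:} \emph{Energy bound.} Let $r\in(0,1)$ and $s\le t$. We split $[0,s]$ at $t-r$, if this point lies in it. By~\eqref{e:lip} and the bound on $\partial_tU_j$,
$$\|\bar u_j(s)-\bar u_j(0)\|_1+\ell^{-1}\|U_j(s)\|_2^2\le CM(t-r)+C(r+\ell^{-1})M(t).$$
Also $\|u_j(s)-\bar u_j(s)\|_2\le C\ell^{-1}M(t)$. Inserting these bounds in~\eqref{e:energy}, we find
$$M(t)\le CM(t-r)+C(r+\ell^{-1})M(t).$$
For a small fixed $r$ the last term is absorbed. Finitely many iterations give $M(T)\le C$.

{\bf Step 3:} \emph{Compactness of the slip.} Fix $t$. By~\eqref{e:W1} and~\eqref{e:lip}, the functions $\bar u_j(t)$ are bounded in $L^1_\loc$. We apply~\eqref{e:goodh} to $g=u_j(t)$ and denote by $A_h$ the average over the cube $y+(0,h)^N$. Then $\|\nabla A_h\bar u_j(t)\|_1\le C$. Moreover, by~\eqref{e:slip} and~\eqref{e:round},
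$$\|A_h\bar u_j(t)-\bar u_j(t)\|_2\le C(\eps\ell)^{1/2}+Ch^{1/4}\|u_j(t)\|_{H^{1/4}}\to0.$$
Hence $(\bar u_j(t))_j$ is precompact in $L^1_\loc$. By~\eqref{e:lip} and the Arzel\`a--Ascoli argument, a subsequence converges uniformly in $t$ to a continuous limit $u$. By~\eqref{e:round}, so does $u_j$.

{\bf Step 4:} \emph{Proof of~\eqref{e:Uzero}.} Let $U_\infty$ be a weak limit point of $\ell^{-1/2}U_j$ in $H^1((0,T)\times\Omega)$. Since the horizon is finite, $[U_j]=\I u_j$ is bounded in $L^1_\loc$. Thus $[U_\infty]=0$, and by~\eqref{e:bulk} the function $U_\infty$ solves the equations of elastodynamics in the whole space. By~\eqref{e:bulk} again, for $\Theta\in H^1(\R^{N+1})$ the functions $t\mapsto\ell^{-1/2}\int\partial_tU_j\cdot\Theta\,\de x$ are uniformly Lipschitz. Hence both initial conditions pass to the limit, and they vanish by~\eqref{e:W1}. It follows that $U_\infty=0$, and Rellich's theorem gives~\eqref{e:Uzero}.
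\end{proof}

We now work along the subsequence of Lemma~\ref{l:comp}.

\begin{lemma}[Quantization]\label{l:quant}
The distribution $Du$ is a measure on $(0,T)\times\R^N$. For all $\chi\in C_c^\infty((0,T)\times\R^{N+1})$ and $\xi\in\R^{1+N}$,
\begin{gather}
\int\chi^2\,\de|\xi\cdot Du|\le\liminf_{j\to\infty}\frac\pi\ell\int|\xi\cdot\eta|\,\big|\mathcal F[\chi U_j]\big|^2\,\de\eta,\label{e:quant}\\
\int\chi^2\,\de|Du|\le C\liminf_{j\to\infty}\frac1\ell\iint\chi^2e(\partial U_j)\,\de x\,\de t,\label{e:BV}
\end{gather}
where $\chi$ is evaluated at $z=0$ on the left, and $C$ does not depend on $\chi$. In particular, $|Du|(I\times\R^N)\le C|I|$ for every open interval $I\subset(0,T)$.
\end{lemma}

\begin{proof}
We may assume $|\xi|=1$. We have $[\chi U_j]-\I(\chi u_j)=[\mathcal K_\chi U_j]$. By Lemma~\ref{l:riesz}$(ii)$ and~\eqref{e:trace}, this function has $H^{1/2}$ norm $O(\alpha\sqrt\ell)$, while $\|[\chi U_j]\|_{H^{1/2}}=O(\sqrt\ell)$. So, by~\eqref{e:incr}, the right-hand side of~\eqref{e:quant} is finite and at least
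$$\liminf_{j\to\infty}\frac1\ell\int_Jh^{2\alpha-2}\|\delta_{h\xi}(\chi u_j)\|_2^2\,\de h.$$
By~\eqref{e:slip} and~\eqref{e:round}, we have $\|\delta_{h\xi}(\chi u_j)-\chi\,\delta_{h\xi}\bar u_j\|_2^2\le C(\eps+h^2)\ell$ for $h\in J$. By~\eqref{e:J}, the integral of this error against $h^{2\alpha-2}\de h$ on $J$ is bounded. We can therefore replace $\delta_{h\xi}(\chi u_j)$ by $\chi\,\delta_{h\xi}\bar u_j$.

Let $\varphi$ be smooth with $|\varphi|\le1$. Since $\delta_{h\xi}\bar u_j$ is integer-valued,
$$\frac1h\|\chi\,\delta_{h\xi}\bar u_j\|_2^2\ge\frac1h\int\chi^2\varphi\,\delta_{h\xi}\bar u_j\,\de X=\int\bar u_j\,\frac{\delta_{-h\xi}(\chi^2\varphi)}h\,\de X.$$
The last integral tends to $-\int u\,\xi\cdot D(\chi^2\varphi)\,\de X$, uniformly for $h\in J$. We integrate against $\ell^{-1}h^{2\alpha-1}\de h$, use~\eqref{e:J}, and take the supremum over $\varphi$. This shows that $Du$ is a measure and proves~\eqref{e:quant}. Estimate~\eqref{e:BV} follows from~\eqref{e:quant}, \eqref{e:trace}, Korn's inequality for $\chi U_j$, and~\eqref{e:Uzero}.
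\end{proof}

\begin{proposition}[Liminf inequality]\label{p:liminf}
Let $\zeta\colon[0,T]\to[0,\infty)$ and $\sigma\colon[0,T]\to[0,\sigma_0]$ be smooth. Then
$$\liminf_{j\to\infty}\frac1\ell\iint\zeta\,\mathcal Q_\sigma(\partial U_j)\,\de x\,\de t\ge\int_{(0,T)\times\R^N}\zeta\,Y_\sigma\cdot\de Du.$$
\end{proposition}

\begin{proof}
{\bf Step 1:} \emph{Constant coefficients.} Let $Q$ and $\xi$ be the values of $\mathcal Q_\sigma$ and $Y_\sigma$ at a fixed point with $z=0$. Let $\chi\in C_c^\infty((0,T)\times\R^{N+1})$. We show that
\begin{equation}\label{e:frozen}
\liminf_{j\to\infty}\frac1\ell\iint\chi^2Q(\partial U_j)\,\de x\,\de t\ge\int\chi^2\,\de|\xi\cdot Du|.
\end{equation}
Set $V_j\coloneqq\ell^{-1/2}\chi U_j$. These functions are bounded in $H^1(\R\times\Omega)$, and they tend to zero in $L^2$ by~\eqref{e:Uzero}. By~\eqref{e:Uzero} and Plancherel's theorem, the quantity on the left of~\eqref{e:frozen} equals $\int Q^\eta(\hat V_j(\eta,\cdot))\,\de\eta+o(1)$.

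Testing~\eqref{e:bulk} with $\chi\Theta$, we find
$$\cB(V_j,\Theta)=\iint\big(K_j:\partial\Theta+H_j\cdot\Theta\big)\,\de x\,\de t\quad\text{for all $\Theta\in H^1(\R^{N+2})$},$$
where $|K_j|\le C\ell^{-1/2}|U_j||\partial\chi|$ and $|H_j|\le C\ell^{-1/2}|\partial U_j||\partial\chi|$. Thus $\|K_j\|_2\to0$ and $\|H_j\|_2\le C$. Taking the Fourier transform in $X$, we obtain, for a.e.\ $\eta$,
$$\|\hat V_j(\eta,\cdot)\|_{\eta,*}\le\|\hat K_j(\eta,\cdot)\|_2+|\eta|^{-1}\|\hat H_j(\eta,\cdot)\|_2.$$
Fix $\Lambda>1$. We use $Q^\eta\ge0$ for $|\eta|\le\Lambda$ and~\eqref{e:cell} for $|\eta|>\Lambda$. With the Cauchy--Schwarz inequality, this gives
$$\int Q^\eta(\hat V_j)\,\de\eta\ge\pi\int|\xi\cdot\eta|\,\big|\mathcal F[V_j]\big|^2\,\de\eta-C\Lambda\|[V_j]\|_2^2-C\|K_j\|_2-\frac C\Lambda.$$
By~\eqref{e:trace}, $\|[V_j]\|_2\to0$. We let $j\to\infty$, using~\eqref{e:quant}, and then $\Lambda\to\infty$. This proves~\eqref{e:frozen}.

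If $Q$ is instead the value of $\mathcal Q_\sigma$ at a point with $z\ne0$, then $Q^\eta\ge0$ shows that the left-hand side of~\eqref{e:frozen} is nonnegative.

{\bf Step 2:} \emph{Localization.} Let $B\subset\R^{N+1}$ be a ball outside which $w$ and $Y_\sigma$ vanish. Outside $B$ we have $\mathcal Q_\sigma=(1-c_0d^2)e\ge0$ pointwise. Given a small $r>0$, choose finitely many $\chi_i\in C_c^\infty((0,T)\times\R^{N+1})$, with supports of diameter at most $r$, such that $\sum_i\chi_i^2\le1$, with equality on $[r,T-r]\times B$. In each support we pick a point, lying on $\{z=0\}$ if the support meets this set.

Inserting the factor $\sum_i\chi_i^2$ on both sides of the desired inequality produces an error of at most $Cr$, by the energy bound and the last claim of Lemma~\ref{l:quant}. The coefficients of $\zeta\mathcal Q_\sigma$ and $\zeta Y_\sigma$ are Lipschitz, so freezing them at the chosen points costs another $Cr$. We apply Step 1 to each $\chi_i$, sum over $i$, and let $r\to0$.
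\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}$(i)$--$(ii)$]
Choose $L\ge\max\{\sigma_0^{-1},\|\Div Z\|_\infty\}$ and set
$$\theta(t)\coloneqq\mathrm e^{-Lt}-\mathrm e^{-LT},\qquad\zeta\coloneqq-\theta'>0,\qquad\sigma\coloneqq\theta/\zeta\in[0,1/L].$$
We apply~\eqref{e:inner} to the field $\theta Z$, multiplied by cut-offs in time that increase to $1$ on $(0,T)$ and have bounded total variation. By Lemmas~\ref{l:riesz}$(ii)$ and~\ref{l:comp}, the term containing $\cB$ is $O(\alpha\ell)$, uniformly in the cut-off. There is no boundary term at $t=T$, since $\theta(T)=0$. The one at $t=0$ is given by the data, which are attained strongly. The potential $W$ appears with the factor $\theta'+\theta\Div Z\le0$, so it can be dropped. We obtain
\begin{align*}
\frac1\ell\iint\zeta\,(Q_0-\sigma Q_1)(\partial U_j)\,\de x\,\de t&\le\frac{\theta(0)}\ell\Big(\cE_j(0)+\int V_j^0\cdot(w(0)\cdot\nabla_y)U_j^0\,\de x\Big)\\
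&\quad-\theta(0)\int f(0)u_j^0\,\de y-\int u_j\Div(\theta fZ)\,\de X+C\alpha.
\end{align*}
The second line converges to $\int\theta fZ\cdot\de Du$, where the integral is over $(0,T)\times\R^N$. By~\eqref{e:W2}, \eqref{e:W3}, and $w\cdot n=-v$, the first term on the right converges to
$$\theta(0)\int_{\Gamma_0}\Psi(\nu)\,\de\cH^{N-1}=-\theta(0)\int u(0)\Div Y(0)\,\de y=-\int(\theta'Y+\theta G)\cdot\de Du.$$
The first equality uses $Y\cdot\nu=\Psi(\nu)$ on $\Sigma$ and $u(0)=u^*(0)$. The second one follows from~\eqref{e:null} by integration by parts. Altogether,
$$\limsup_{j\to\infty}\frac1\ell\iint\zeta\,\big(\mathcal Q_\sigma+c_0d^2e\big)(\partial U_j)\,\de x\,\de t\le\int\zeta\,Y_\sigma\cdot\de Du.$$
Comparison with Proposition~\ref{p:liminf} yields~\eqref{e:norad}.

By~\eqref{e:norad} and~\eqref{e:BV}, the measure $Du$ vanishes off $\Sigma$. Hence $u-u^*$ is locally constant off $\Sigma$. The flow of $Z$ preserves $\Sigma$, so every point outside $\Sigma$ is joined to $\{t=0\}$ by a path that avoids $\Sigma$. Since $u(t)-u^*(t)\to0$ in $L^1_\loc$ as $t\to0$, we conclude that $u=u^*$. The limit does not depend on the subsequence, so $(i)$ and~\eqref{e:norad} hold for the whole sequence.

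It remains to identify the limit of the energy. Write $P=(P^0,P')$. By homogeneity, $\Psi(\nu)-v\,\partial_\omega\Psi(\nu)=P'\cdot n$ and $\partial_tP\cdot\nu=0$. Using~\eqref{e:string}, we get
$$\frac{\de}{\de t}\int_{\Gamma_t}P'\cdot n\,\de\cH^{N-1}=\int_{\Gamma_t}\big(\partial_tP'\cdot n-v\operatorname{div}_yP'\big)\,\de\cH^{N-1}=\int_{\Gamma_t}fv\,\de\cH^{N-1}.$$
The last integral is the pairing of $f(t)$ with $\partial_tu^*(t)$. Thus the energy of the string satisfies the limit of the identity~\eqref{e:energy} divided by $\ell$. Together with~\eqref{e:W2} and $(i)$, this proves $(ii)$.
\end{proof}

\section{Solutions and well-prepared data}\label{s:exist}

\subsection{Existence of solutions}

\begin{proof}[Proof of Proposition~\ref{p:exist}]
Since $m\ge\eps^\alpha>0$, the operator $\I^{-1}$ is bounded on every space $H^s$. In this proof, constants may depend on $\alpha$ and $\eps$.

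{\bf Step 1:} \emph{Existence.} Let $U_i$ be Galerkin approximations of~\eqref{e:weak} in increasing finite-dimensional subspaces of $\mathcal X$ with dense union, with strongly converging data. They satisfy~\eqref{e:energy}. Since $\|u_i\|_2\le C\|U_i\|_{H^1}$, the inequalities of Korn and Gronwall bound $(U_i,\partial_tU_i)$ in $L^\infty(0,T;\mathcal X\times L^2)$. Along a subsequence, $U_i(t)\rightharpoonup U(t)$ in $\mathcal X$ for every $t$. Hence $u_i(t)\to u(t)$ in $L^2_\loc$, and $U$ satisfies~\eqref{e:weak}.

The equation shows that $(U,\partial_tU)$ is weakly continuous and takes the prescribed initial values. By lower semicontinuity, \eqref{e:energy} holds with $\le$ for a.e.\ $t$. Therefore $\limsup_{t\to0}\cE(t)\le\cE(0)$ outside a null set. Since $u\in C([0,T];L^2)$, the quadratic part of the energy converges, and the data are attained strongly.

{\bf Step 2:} \emph{Proof of~\eqref{e:inner}.} Let $U$ be any solution. Let $S_r$ be the convolution in $X$ with an even mollifier of width $r$, and set $U_r\coloneqq S_rU$ and $u_r\coloneqq S_ru$. For small $r$, the function $\Theta\coloneqq S_r(Z\cdot DU_r-\mathcal C_wU_r)$ is admissible in~\eqref{e:weak}, and $\I^{-1}[\Theta]=S_r(Z\cdot Du_r)$. An integration by parts in $X$ gives $\cB(U_r,Z\cdot DU_r)=-\iint\cT_Z(\partial U_r)$. Thus
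$$\iint\cT_Z(\partial U_r)\,\de x\,\de t+\cB(U_r,\mathcal C_wU_r)=\int S_r\Big(\frac1\eps W'(u)-\ell f\Big)\,Z\cdot Du_r\,\de X.$$
As $r\to0$, the left-hand side converges to the first two terms of~\eqref{e:inner}.

By the trace theorem in space-time, $u\in H^{1/2}((0,T)\times\R^N)$. Since $W'$ is Lipschitz and $W'(0)=0$, the functions $S_rW'(u)-W'(u_r)$ are bounded in $H^{1/2}$, locally in time. They tend to zero in $L^2$, hence weakly in $H^{1/2}$. On the other hand, $Z\cdot Du_r$ converges strongly in $H^{-1/2}$. We can therefore replace $S_rW'(u)$ by $W'(u_r)$. Since $\int W'(u_r)Z\cdot Du_r\,\de X=-\int W(u_r)\Div Z\,\de X$, we obtain~\eqref{e:inner} in the limit.
\end{proof}

\subsection{Construction of the data}

\begin{proof}[Proof of Theorem~\ref{t:main}$(iii)$]
{\bf Step 1:} \emph{The straight dislocation.} For $\nu\in\mathcal S$, $r\in\R$, and $z\ne0$, we define
$$
\Theta_\nu(r,z)\coloneqq\frac1\pi\operatorname{Im}\int_1^\infty\mathrm e^{i\lambda r}\Phi_\nu(\lambda z)\,\frac{\de\lambda}\lambda,\qquad F^\nu(r,z)\coloneqq\frac1\pi\operatorname{Im}\int_0^\infty\mathrm e^{i\lambda r}(\partial^\nu\Phi_\nu)(\lambda z)\,\de\lambda.
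$$
The field $F^\nu$ is $(-1)$-homogeneous. It differs from $(\nu_0\partial_r\Theta_\nu,\dots,\nu_N\partial_r\Theta_\nu,\partial_z\Theta_\nu)$ by an integral over $\lambda\in(0,1)$, which is smooth on each closed half-plane.

Let $\rho\coloneqq(r^2+z^2)^{1/2}$. We use the decay of $\Phi_\nu$ if $|z|\ge|r|$, and integrate by parts in $\lambda$ otherwise. This gives
$$|\Theta_\nu|\le C\log(2+1/\rho),\qquad|F^\nu|\le C/\rho,\qquad|\partial_rF^\nu|\le C/\rho^2.$$
The same bounds hold for the derivatives with respect to $\nu$, locally uniformly in $\mathcal S$. The jump of $\Theta_\nu$ across $\{z=0\}$ is $\frac b\pi\int_1^\infty\lambda^{-1}\sin(\lambda r)\,\de\lambda$. Thus $[\Theta_\nu]-\frac12\operatorname{sign}r$ is smooth and independent of $\nu$. Finally, for every quadratic form $Q$, homogeneity and Plancherel's theorem in $r$ give
\begin{equation}\label{e:prelog}
\int_{\mathbb S^1}Q(F^\nu)\,\de\cH^1=\sum_\pm\int_\R Q(F^\nu(r,\pm1))\,\de r=\frac1\pi Q^\nu(\Phi_\nu).
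\end{equation}

{\bf Step 2:} \emph{The data.} We evaluate $\phi$ and $\nu=D\phi$ at $t=0$, and we now write $\rho(x)\coloneqq\dist(x,\Gamma_0\times\{0\})$. Let $\chi$ be a cut-off equal to $1$ near $\{\rho=0\}$ and supported in $\{\rho<r_0\}$. Set
$$\tilde U\coloneqq\chi\,\Theta_{\nu(y)}(\phi(y),z)+R,\qquad\tilde V\coloneqq\chi\,v(y)\,\partial_r\Theta_{\nu(y)}(\phi(y),z).$$
The jump of the first term of $\tilde U$ differs from $u^*(0)$ by a function in $C_c^\infty(\R^N)$. We can therefore choose $R$, compactly supported and smooth on each closed half-space, such that $[\tilde U]=u^*(0)$. By Step 1, the field $\tilde F\coloneqq(\tilde V,\nabla\tilde U)$ satisfies $|\tilde F|\le C/\rho$ and $|\nabla_y\tilde F|\le C/\rho^2$. Moreover, $\tilde F=F^\nu(\phi,z)+O(|\log\rho|)$ as $\rho\to0$.

We define
$$U_j^0\coloneqq\I(\varrho_\eps*\tilde U),\qquad V_j^0\coloneqq\I(\varrho_\eps*\tilde V).$$
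The slip is $u_j^0=\varrho_\eps*u^*(0)$. It converges to $u^*(0)$ in $L^1$ and satisfies $\frac1\eps\int W(u_j^0)\,\de y\le C$.

Let $Q(x,\cdot)$ be a quadratic form with bounded continuous coefficients. The measures $\ell^{-1}\rho^{2\alpha-1}\de\rho$ on $(4\eps,1)$ converge to the Dirac mass at $0$. We use Lemma~\ref{l:sing}, polar coordinates around $\Gamma_0$, and~\eqref{e:prelog} to obtain
\begin{align*}
\lim_{j\to\infty}\frac1\ell\int Q\big(x,(V_j^0,\nabla U_j^0)\big)\,\de x&=\lim_{j\to\infty}\frac1\ell\int_{\{4\eps<\rho<1\}}\rho^{2\alpha}Q(x,\tilde F)\,\de x\\
&=\frac1\pi\int_{\Gamma_0}Q^\nu(\Phi_\nu)\,\de\cH^{N-1}.
\end{align*}
The proof of Lemma~\ref{l:Psi} shows that $\partial_\omega\Psi(\nu)=-\frac v\pi\|\Phi_\nu\|_2^2$. Hence the choices $Q=e$ and $Q(x,F)=\varphi(x)F_0\cdot F_i$, with $\varphi\in C_c^\infty(\R^{N+1})$, give~\eqref{e:W2} and~\eqref{e:W3}. Finally, $U_j^0$ is bounded in $L^2$, and $(V_j^0,\nabla U_j^0)$ is bounded in $L^1$ and is $O(\sqrt\ell)$ in $L^2$. This gives~\eqref{e:W1}.
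\end{proof}

\appendix

\section{Riesz potentials}

\begin{proof}[Proof of Lemma~\ref{l:riesz}]
$(i)$ For $\alpha=0$ we have $m=1$, so let $\alpha>0$. The function $\tilde\varrho(k)\coloneqq\int\varrho(y)\mathrm e^{-ik\cdot y}\,\de y$ satisfies $\max\{0,1-|k|\}\le\tilde\varrho(k)\le1$, and
$$m(k)=\eps^\alpha+\alpha\int_\eps^1\tilde\varrho(sk)s^{\alpha-1}\,\de s.$$
Hence $\eps^\alpha\le m\le1$. Since $\eps^\alpha=\alpha\int_0^\eps s^{\alpha-1}\de s$, we also have
$$m(k)\ge\alpha\int_0^{1/\langle k\rangle}(1-s|k|)s^{\alpha-1}\,\de s\ge(1-\alpha)\langle k\rangle^{-\alpha}.$$

$(ii)$ We have $|\nabla m(k)|\le C\alpha\int_0^1s^\alpha(1+s|k|)^{-2}\,\de s\le C\alpha\langle k\rangle^{-1-\alpha}$. By the mean value theorem, Peetre's inequality, and $(i)$,
$$\langle k'\rangle\Big|1-\frac{m(k)}{m(k')}\Big|\le C\alpha\langle k-k'\rangle^3.$$
Up to a constant, the kernels of $\mathcal K_\chi$ and $\mathcal C_w$ in Fourier variables are $\hat\chi(k-k')$ and $ik'\cdot\hat w(k-k')$, each multiplied by $1-m(k)/m(k')$. The claim follows from Young's inequality, because $\int\langle k\rangle^3|\hat\chi|\,\de k\le C\|\chi\|_{H^5}$ for $N\le2$.

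$(iii)$ Since $4\alpha\le1$, Bernoulli's inequality gives $h^{2\alpha}\le\langle\eta\rangle^{-2\alpha}\big(1+4\alpha(h\langle\eta\rangle)^{1/2}\big)$. Let $a\coloneqq\xi\cdot\eta$. We have
$$\int_0^\infty h^{-2}|\mathrm e^{iha}-1|^2\,\de h=\pi|a|,\qquad\int_0^\infty h^{-3/2}|\mathrm e^{iha}-1|^2\,\de h=C|a|^{1/2}.$$
Together with $(i)$, this yields
$$\int_0^\infty h^{2\alpha-2}|\mathrm e^{iha}-1|^2\,\de h\le\langle\eta\rangle^{-2\alpha}\big(\pi|a|+C\alpha\langle\eta\rangle\big)\le m(k)^2\big(\pi|a|+C\alpha\langle\eta\rangle\big).$$
We multiply by $|\hat g(\eta)|^2$ and integrate.
\end{proof}

The last lemma shows that $\I$ acts on a field with a line singularity, at leading order, as multiplication by the $\alpha$-th power of the distance. The corresponding computation for a point singularity in the plane is in~\cite[Section~4]{ACFS}.

\begin{lemma}\label{l:sing}
Let $\rho(x)\coloneqq\dist(x,\Gamma_0\times\{0\})$. Let $F$ be a field on $\Omega$ with bounded support such that $|F|\le C/\rho$ and $|\nabla_yF|\le C/\rho^2$. Then
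$$\big\|\I(\varrho_\eps*F)-\rho^\alpha\mathbf 1_{\{4\eps<\rho<1\}}F\big\|_2^2\le C(1+\alpha^2\ell).$$
\end{lemma}

\begin{proof}
We write $\I(\varrho_\eps*F)=\int F_s\,\de\lambda(s)$, where $F_s\coloneqq\varrho_s*\varrho_\eps*F$. Here $\lambda$ is the probability measure with an atom of mass $\eps^\alpha$ at $0$ and density $\alpha s^{\alpha-1}$ on $(\eps,1)$. Note that $\lambda([0,s])=s^\alpha$ for $s\in[\eps,1]$.

Let $r\coloneqq\max\{s,\eps\}$. Integrating $1/\rho$ over horizontal balls of radius $r$, we find
\begin{equation}\label{e:Fs}
|F_s(x)|\le\frac Cr\log\Big(2+\frac r{|z|}\Big)\quad\text{for all $x\in\Omega$}.
\end{equation}
The gradient bound gives
\begin{equation}\label{e:Fs2}
|F_s(x)-F(x)|\le\frac{Cr}{\rho(x)^2}\quad\text{if $r\le\rho(x)/4$}.
\end{equation}
On $\{4\eps<\rho<1\}$ we use~\eqref{e:Fs2} for $s\le\rho/4$ and~\eqref{e:Fs} for $s>\rho/4$. Since $|(\rho/4)^\alpha-\rho^\alpha|\le C\alpha\rho^\alpha$, we obtain
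$$\big|\I(\varrho_\eps*F)-\rho^\alpha F\big|\le\frac{C\eps}{\rho^2}+C\alpha\rho^{\alpha-1}\log\Big(2+\frac\rho{|z|}\Big).$$
The logarithm is square integrable in the polar angle around $\Gamma_0$. Hence the square of the right-hand side has integral at most $C(1+\alpha^2\ell)$ over this set.

On $\{\rho\le4\eps\}$, estimate~\eqref{e:Fs} gives $|F_s|\le C\eps^{-1}\log(2+\eps/|z|)$ for all $s$. On $\{\rho\ge1\}$, estimates~\eqref{e:Fs}--\eqref{e:Fs2} give $|F_s|\le C\log(2+1/|z|)$, and the supports are uniformly bounded. Both sets therefore contribute at most a constant.
\end{proof}

\end{document}
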